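\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\veps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\vphi}{\varphi}
\newcommand{\nn}{\mathbf n}
\newcommand{\ii}{\mathrm i}
\newcommand{\mc}{\mathcal}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nd}[1]{[\![#1]\!]}

\title{\textsc{Global regularity and asymptotics of fast rotating incompressible fluids in ellipsoids}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsubsection*{Abstract}
{\footnotesize We consider a three-dimensional incompressible fluid in a rapidly rotating ellipsoid, with large ill-prepared initial data. For almost every ellipsoid, we prove that the Navier-Stokes equations with Navier slip conditions have a global strong solution once the rotation is fast enough, and that the lifespan of smooth solutions of the Euler equations tends to infinity with the rotation speed. This covers every spheroid about the rotation axis whose aspect ratio is transcendental. In all ellipsoids, we obtain a lifespan which is uniform in the rotation speed, and we identify the weak limit. A compensated compactness argument shows that the limit equation for the mean flow is linear. We turn this fact into a priori bounds by means of a Legendre operator which commutes with the Coriolis force.}

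\paragraph*{2020 Mathematics Subject Classification:}{\small 35Q35 (primary); 35B25, 35B65, 35Q86, 76U05 (secondary).}

\paragraph*{Keywords:}{\small rotating fluids; global regularity; ellipsoid; inertial waves; low Rossby number; compensated compactness.}

\section{Introduction}

Let $\Omega\subset\R^3$ be a smooth bounded container, filled with an incompressible fluid and rotating about the axis $e_3$. In the rotating frame, the velocity $u$ and the pressure $\Pi$ obey
\begin{equation}\label{eq:NSC}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u+\dfrac1\veps\,e_3\times u+\nabla\Pi-\nu\Delta u=0\\[1ex]
\dv u=0\,,\qquad u_{|t=0}=u_0\,.
\end{array}\right.
\end{equation}
Here $\veps\in\,]0,1]$ is the Rossby number and $\nu\geq0$ is the viscosity. We ask whether fast rotation prevents singularities for data of arbitrary size.

The answer is known in flat geometries. In periodic boxes, Babin, Mahalov and Nicolaenko proved global regularity for $\nu>0$ and small $\veps$, first in the non-resonant case \cite{BMN1} (see also \cite{Ga}) and then in general \cite{BMN2}. In the whole space the result follows from dispersion \cite{CDGG,IT}, which also gives long lifespans when $\nu=0$ \cite{KLT}. Straight cylinders are studied in \cite{MN}, and horizontal plates with Ekman layers in \cite{MR}.

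To the best of our knowledge, the question has remained open in every container of non-constant height, including the ellipsoids by which planetary cores are modelled. Two difficulties arise. There is no dispersion. Moreover, the Coriolis term, once projected on divergence-free fields, does not commute with derivatives, so that the usual $H^s$ estimates lose a factor $e^{Ct/\veps}$. In some containers inertial waves do focus on attractors (see \cite{RGV}, and \cite{CS} for a mathematical model). Thus even a lifespan independent of $\veps$ is a problem for ill-prepared data. The recent work of Chemin, Fanelli and Gallagher \cite{CFG} treats a class of topographies with no-slip conditions and vanishing viscosity, but it concerns weak solutions and well-prepared data. For a related shallow water model with large topography, uniform bounds are listed as open in \cite{DDM}.

\medbreak
We answer the question for \emph{almost every ellipsoid}, with slip boundary conditions. Our starting point is the work of Fanelli and Gallagher \cite{FG} on planar fluids of variable density. They show that a non-constant density forces the limit flow to follow its level lines. They then use the wave system, written for the vorticity, to prove that the convective term is a Lagrange multiplier plus a small time derivative. As a result the limit equation is \emph{linear}. This compensated compactness method goes back to Lions and Masmoudi \cite{LM} and to Gallagher and Saint-Raymond \cite{GS}.

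Here the height of the container takes the role of the density, and the same mechanism gives a linear equation for the mean flow. The underlying cancellation was found at the level of normal modes by Greenspan \cite{Gr}. If no three waves resonate, the waves obey linear equations too. The limit system then cannot blow up, and we transfer this information to \eqref{eq:NSC}, following the general scheme of \cite{BMN1,Ga}.

The transfer requires a subcritical norm which is conserved by the rotation. Inertial modes of ellipsoids are polynomials, as is known since Bryan \cite{Br}, and they form a complete family \cite{BR}. Colin de Verdi\`ere and Vidal \cite{CV} studied their spectrum with the help of a Legendre operator $\Lambda$ which commutes with the projected Coriolis force. We take our norms from $\Lambda$. The new ingredients are the following:
\begin{itemize}
\item the viscous term is coercive for the norm of $\Lambda^{1/2}$, although $\Lambda$ degenerates at the boundary and does not preserve the Navier condition;
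\item the convective term is subcritical for this norm, and obeys tame estimates in the higher ones;
\item three-wave resonances are absent in almost every ellipsoid.
\end{itemize}

The results are stated in Section \ref{s:results}. Section \ref{s:sing} contains the uniform bounds, and Section \ref{s:limit} the passage to the limit. The viscous and inviscid cases are concluded in Sections \ref{s:visc} and \ref{s:euler}. Resonances are studied in Section \ref{s:res}. Some inequalities for polynomials are collected in Appendix \ref{app}.

\section{Assumptions and results}\label{s:results}

\subsection{Main assumptions}

From now on $\Omega=A(B)$, where $B$ is the open unit ball and $A\in GL_3(\R)$. The axes of $\Omega$ need not be aligned with $e_3$. Let $\nn$ be the outer normal and $Du$ the symmetric part of $\nabla u$. On $\partial\Omega$ we impose $u\cdot\nn=0$ and, if $\nu>0$, the Navier condition
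\begin{equation}\label{eq:navier}
\bigl(2\,Du\,\nn+\alpha u\bigr)\times\nn=0\,,
\end{equation}
with a fixed friction coefficient $\alpha\geq0$. Constants may depend on $\Omega$, $\nu$ and $\alpha$, but never on $\veps$.

We denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and scalar product of $L^2(\Omega)$. Let $H$ be the space of divergence-free $L^2$ fields tangent to $\partial\Omega$, let $\mathbb P$ be the orthogonal projector onto $H$, and set $V:=H\cap H^1(\Omega)$. The operator
$$Lu:=\mathbb P(e_3\times u)$$
is bounded and skew-adjoint on $H$. Spaces are complexified when needed, and forms are then antilinear in their last argument. By Lemma \ref{l:poly} below, $H$ is the Hilbert sum of the eigenspaces $E_\lam:=\ker(L-\ii\lam)$, where $\lam$ runs over a countable symmetric set $\Sigma\subset[-1,1]$.

\begin{defin}
The ellipsoid $\Omega$ is \emph{non-resonant} if no three non-zero elements of $\Sigma$, distinct or not, have sum zero.
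\end{defin}

\subsection{Energy inequality, weak and strong solutions}\label{ss:weak}

Set
$$a(u,\vphi):=2\int_\Omega Du:D\bar\vphi+\alpha\int_{\partial\Omega}u\cdot\bar\vphi\,,\qquad b(u,w,\vphi):=\int_\Omega(u\cdot\nabla w)\cdot\bar\vphi\,.$$
Korn's inequality reads $\|u\|_{H^1}^2\leq C\bigl(a(u,u)+\|u\|^2\bigr)$. The weak form of the problem is
\begin{equation}\label{eq:weak}
\frac d{dt}\langle u,\vphi\rangle+\nu\,a(u,\vphi)+b(u,u,\vphi)+\frac1\veps\langle Lu,\vphi\rangle=0\,.
\end{equation}
For $\nu>0$, a \emph{Leray solution} is a weakly continuous $u:\R_+\to H$ which belongs to $L^2_{\rm loc}(\R_+;V)$, satisfies \eqref{eq:weak} for all $\vphi\in V$, and obeys
\begin{equation}\label{eq:energy}
\|u(t)\|^2+2\nu\int_s^ta(u,u)\leq\|u(s)\|^2\qquad(t\geq s)
\end{equation}
for $s=0$ and almost every $s>0$.

For fixed $\veps$ the Coriolis term is a bounded linear perturbation, so the following classical facts apply.
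\begin{itemize}
\item[(a)] If $\nu>0$ and $u_0\in V$, there is a unique maximal \emph{strong solution}, which belongs to $\mc C([0,T_\veps[\,;V)\cap L^2_{\rm loc}([0,T_\veps[\,;H^2)$. Every Leray solution with datum $u_0$ coincides with it on $[0,T_\veps[$. If it stays bounded in $L^4(\Omega)$, then $T_\veps=+\infty$. This is Serrin's theory \cite{Se}, combined with the Stokes regularity of \cite{SS}.
\item[(b)] If $\nu=0$ and $u_0\in H\cap H^7$, there is a unique maximal solution in $\mc C([0,T_\veps[\,;H^7)$. It is unique among Lipschitz solutions, and it can be continued as long as its Lipschitz norm stays bounded \cite{Te,Fe}.
\end{itemize}

\subsection{Statement of the results}

Our main result concerns viscous fluids.

\begin{thm}\label{t:NS}
Let $\nu>0$ and let $\Omega$ be non-resonant. For every $R>0$ there exist $\veps_0>0$ and $M>0$ such that, for all $\veps\leq\veps_0$ and all $u_0\in V$ with $\|u_0\|_{H^1}\leq R$, the strong solution of \eqref{eq:NSC}--\eqref{eq:navier} is global, and
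$$\sup_{t\geq0}\|u(t)\|_{L^4}\leq M\,.$$
Moreover, given $\delta>0$, there is $\veps_1(R,\delta)>0$ such that, for $\veps\leq\veps_1$, every Leray solution with $\|u_0\|\leq R$ is strong on $[\delta,+\infty[$.
\end{thm}

Its inviscid counterpart is the following.

\begin{thm}\label{t:euler}
Let $\nu=0$.
\begin{itemize}
\item[(i)] In every ellipsoid there is $c>0$ such that $T_\veps\geq c/\|u_0\|_{H^7}$ for all $\veps\in\,]0,1]$.
\item[(ii)] If $\Omega$ is non-resonant, then for all $R,T>0$ there is $\veps_0>0$ such that $T_\veps>T$ whenever $\veps\leq\veps_0$ and $\|u_0\|_{H^8}\leq R$.
\end{itemize}
\end{thm}

The assumption on the container is generic, and it holds in explicit cases.

\begin{thm}\label{t:generic}
The spheroid $\{x_1^2+x_2^2+x_3^2/c^2<1\}$ is non-resonant for every transcendental $c>0$. The matrices $A$ for which $A(B)$ is resonant lie in a countable union of proper algebraic subsets of $GL_3(\R)$. In particular they form a meagre set of measure zero.
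\end{thm}

Finally, we describe the asymptotic dynamics.

\begin{thm}\label{t:limit}
Let $\nu>0$ and let $\Omega$ be any ellipsoid. Let $(u_\veps)_\veps$ be Leray solutions whose data converge weakly in $H$ to $u_0$. Then $u_\veps\rightharpoonup v$ in $L^2_{\rm loc}(\R_+;V)$, where $v$ is the unique solution in $L^2_{\rm loc}(\R_+;V\cap E_0)$ of the linear equation
\begin{equation}\label{eq:mean}
\frac d{dt}\langle v,\vphi\rangle+\nu\,a(v,\vphi)=0\qquad\forall\,\vphi\in V\cap E_0
\end{equation}
whose initial value is the orthogonal projection of $u_0$ on $E_0$. Along a subsequence, there are profiles $U_\lam\in L^2_{\rm loc}(\R_+;V\cap E_\lam)$, with $U_0=v$, such that
$$u_\veps-\sum_{\lam\in\Sigma}e^{-\ii\lam t/\veps}\,U_\lam\longrightarrow0\qquad\text{in }L^2_{\rm loc}(\R_+;H)\,.$$
If $\Omega$ is non-resonant, then for $\lam\neq0$
\begin{equation}\label{eq:wave}
\frac d{dt}\langle U_\lam,\vphi\rangle+\nu\,a(U_\lam,\vphi)+b(v,U_\lam,\vphi)+b(U_\lam,v,\vphi)=0\qquad\forall\,\vphi\in V\cap E_\lam\,.
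\end{equation}
\end{thm}

\begin{rem}
No symmetry, smallness or preparation of the data is assumed. On the other hand, we do not treat no-slip conditions, nor containers other than ellipsoids. We do not know whether the ball is non-resonant, so in the ball we only obtain Theorems \ref{t:euler}(i) and \ref{t:limit} and the uniform bounds of Proposition \ref{p:local}. The thresholds $\veps_0$ and $\veps_1$ are not explicit.
\end{rem}

\section{Study of the singular perturbation}\label{s:sing}

\subsection{Norms conserved by the rotation}

Let $\mc P_N$ be the space of polynomials of degree at most $N$. Let $P_N$ be the orthogonal projector of $L^2(\Omega)$ onto $\mc P_N$, acting componentwise on vector fields, and set $V_N:=V\cap\mc P_N^3$. The next lemma is known \cite{BR,CV}; we include its short proof.

\begin{lemma}\label{l:poly}
One has the orthogonal decomposition $\mc P_N^3=V_N\oplus\nabla\mc P_{N+1}$. Consequently $P_N$ commutes with $\mathbb P$ and with $L$, and $H$ has an orthonormal basis of polynomial eigenvectors of $L$.
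\end{lemma}

\begin{proof}
The two subspaces are orthogonal, so it suffices to count dimensions. Let $q(x):=|A^{-1}x|^2$. Then $V_N$ is the kernel of the map $u\mapsto\bigl(\dv u,(u\cdot\nabla q)_{|\partial\Omega}\bigr)$, from $\mc P_N^3$ to $\mc P_{N-1}\times(\mc P_{N+1})_{|\partial\Omega}$. Multiples of $q-1$ vanish on $\partial\Omega$, so the target has dimension at most $\dim\mc P_{N+1}$. By the divergence theorem the map is not onto. Its rank is therefore at most $\dim\nabla\mc P_{N+1}$, which proves the decomposition.

Thus the self-adjoint operator $\mathbb P$ preserves $\mc P_N^3$, and so it commutes with $P_N$. Constant matrices commute with $P_N$ as well. We conclude by diagonalizing $L$ on each $V_N\ominus V_{N-1}$.
\end{proof}

Set $y:=A^{-1}x$, $\mc E:=x\cdot\nabla_x=y\cdot\nabla_y$ and $Z:=y\times\nabla_y$. The Legendre operator is
\begin{equation}\label{eq:Lambda}
\begin{aligned}
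\Lambda&:=1-\dv_y\bigl((I-y\otimes y)\nabla_y\bigr)\\
&\phantom{:}=1-\Delta_y+\mc E^2+3\mc E\;=\;1-(1-|y|^2)\Delta_y+2\mc E-Z\cdot Z\,.
\end{aligned}
\end{equation}
It is symmetric on polynomials and preserves each $\mc P_N$. Looking at leading terms, we see that it acts on $\mc P_j\ominus\mc P_{j-1}$ as multiplication by $\Lambda_j:=1+j(j+3)$. By Lemma \ref{l:poly}, $\Lambda$ preserves $V_N$ and commutes with $L$. Hence the group $e^{\tau L}$ conserves all the norms
$$|f|_s:=\|\Lambda^{s/2}f\|\,.$$
With $X:=\bigl((1-|y|^2)^{1/2}\nabla_y\,,\,Z\bigr)$, we have $|f|_1^2=\|f\|^2+\|Xf\|^2$. The dissipation will be measured by
$$\nd f^2:=|f|_1^2+\sum_{p=1}^3|\partial_pf|_1^2\,,\qquad\text{where }\partial_p=\partial_{x_p}\,.$$

\subsection{Uniform bounds}

We start with the viscous term. No boundary condition other than $u\cdot\nn=0$ is needed.

\begin{lemma}\label{l:visc}
There are $c,C>0$, independent of $N$, such that
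$$\re a(u,\Lambda u)\geq c\,\nd u^2-C\|u\|^2\qquad\forall\,u\in V_N\,.$$
\end{lemma}

\begin{proof}
Since $\partial_p\mc E=(\mc E+1)\partial_p$, the second expression in \eqref{eq:Lambda} gives
\begin{equation}\label{eq:comm}
\partial_p\Lambda=\Lambda\partial_p+(2\mc E+4)\partial_p=\Lambda\partial_p+\partial_p(2\mc E+2)\,.
\end{equation}
By the divergence theorem, $\re\langle(2\mc E+4)g,g\rangle=\|g\|^2+\int_{\partial\Omega}|g|^2\,x\cdot\nn$. Hence every polynomial $f$ satisfies
\begin{equation}\label{eq:id}
\re\langle\nabla f,\nabla\Lambda f\rangle=\sum_p|\partial_pf|_1^2+\|\nabla f\|^2+\int_{\partial\Omega}|\nabla f|^2\,x\cdot\nn\,.
\end{equation}
Note that $x\cdot\nn$ is bounded below by a positive constant.

For $u,\vphi\in V_N$, an integration by parts yields
$$a(u,\vphi)=\langle\nabla u,\nabla\vphi\rangle+\int_{\partial\Omega}Su\cdot\bar\vphi\,,$$
where the smooth matrix $S$ is $\alpha I$ minus the shape operator of $\partial\Omega$. On $\partial\Omega$ we have $\Lambda=1+2\mc E-Z\cdot Z$, and $Z$ is tangent to $\partial\Omega$. Integrating by parts on this closed surface, we get
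$$\Bigl|\int_{\partial\Omega}Su\cdot\Lambda\bar u\Bigr|\leq C\int_{\partial\Omega}\bigl(|u|^2+|Zu|^2+|u|\,|\nabla u|\bigr)\,.$$
By Young's inequality, the factor $|\nabla u|$ is absorbed by the boundary term in \eqref{eq:id}. The trace inequality gives
$$\int_{\partial\Omega}\bigl(|u|^2+|Zu|^2\bigr)\leq C\bigl(\|u\|\,\|u\|_{H^1}+\|Zu\|\,\|Zu\|_{H^1}\bigr)\leq C\,\|u\|_{H^1}\nd u\,.$$
We conclude by \eqref{eq:ehrling}.
\end{proof}

Identity \eqref{eq:id} has another consequence.

\begin{lemma}\label{l:dense}
For the $H^1$ norm, $\bigcup_NV_N$ is dense in $V$, and $\bigcup_NV_N\cap E_\lam$ is dense in $V\cap E_\lam$.
\end{lemma}

\begin{proof}
By \eqref{eq:id}, $e^{-s\Lambda}$ does not increase the $H^1$ norm of polynomials. By density, it is a strongly continuous contraction semigroup on $H^1(\Omega)$. For $s>0$, \eqref{eq:markov} shows that $P_Ne^{-s\Lambda}u\to e^{-s\Lambda}u$ in $H^1$. Finally, $P_Ne^{-s\Lambda}$ preserves $H$ and each $E_\lam$.
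\end{proof}

We turn to the convective term.

\begin{lemma}\label{l:tri}
For real $u\in V_N$, and for $v\in V$ and $w\in V_N$, one has
\begin{align}
|b(u,u,\Lambda u)|&\leq C\,|u|_1\bigl(\|Xu\|_{L^4}+\|u\|_{H^1}\bigr)\nd u\,,\label{eq:tri1}\\
|b(v,w,\Lambda w)|+|b(w,v,\Lambda w)|&\leq C\,\|v\|_{H^1}\|w\|_{W^{1,7/2}}\nd w\,.\label{eq:tri2}
\end{align}
\end{lemma}

\begin{proof}
We integrate by parts, use \eqref{eq:comm}, and integrate by parts back in the commutator. Since $b(u,u,u)=0$, we obtain
$$b(u,u,\Lambda u)=-\sum_{p,q}\langle u^pu^q,\Lambda\partial_pu^q\rangle+2\,b(u,u,\mc Eu)\,.$$
The sum is bounded by
$$C\,|u\otimes u|_1\nd u\leq C\,\|u\|_{L^4}\bigl(\|u\|_{L^4}+\|Xu\|_{L^4}\bigr)\nd u\,,$$
and the last term by $C\|u\|_{L^4}\|\nabla u\|\,\|\nabla u\|_{L^4}$. Then \eqref{eq:sob} and \eqref{eq:D} give \eqref{eq:tri1}.

The left-hand side of \eqref{eq:tri2} is at most $\bigl(\|v\|_{L^6}\|\nabla w\|_{L^3}+\|w\|_{L^\infty}\|\nabla v\|\bigr)|w|_2$. We conclude by Sobolev embeddings and \eqref{eq:D}.
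\end{proof}

A \emph{Galerkin solution of order $N$} is a real function $u\in\mc C^1(\R_+;V_N)$ which satisfies \eqref{eq:weak} for all $\vphi\in V_N$. It exists globally for any datum in $V_N$, and it obeys \eqref{eq:energy} with equality.

\begin{prop}\label{p:local}
Let $\nu>0$. There is $c>0$ and, for every $M$, a constant $C_M$, both independent of $\veps$ and $N$, such that Galerkin solutions satisfy
\begin{equation}\label{eq:local}
\frac d{dt}|u|_1^2+c\,\nd u^2\leq C_M\qquad\text{whenever }|u|_1\leq M\,.
\end{equation}
In particular, for every $K$ there is $\tau(K)\in\,]0,1]$ such that $|u(t_0)|_1\leq K$ implies $|u|_1\leq K+1$ on $[t_0,t_0+\tau(K)]$.
\end{prop}

\begin{proof}
Take $\vphi=\Lambda u\in V_N$ in \eqref{eq:weak}. The singular term $\langle Lu,\Lambda u\rangle$ vanishes. Apply Lemma \ref{l:visc}, then \eqref{eq:tri1}, then \eqref{eq:ehrling} with $\eta$ small in terms of $M$.
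\end{proof}

\subsection{Constraints on the mean flow}

Weak limits will belong to $E_0$. The next lemma says that they follow the level lines of the height of the container, just as the limits in \cite{FG} follow those of the density. We write $y_h=(y_1,y_2)$ and $y_h^\perp=(-y_2,y_1)$.

\begin{lemma}\label{l:kernel}
One has $E_0=\{u\in H:\partial_3u=0\}$. The dimension of $E_0\cap V_N$ does not depend on $A$. Any two polynomial fields $v,\vphi\in E_0$ commute: $v\cdot\nabla\vphi=\vphi\cdot\nabla v$.
\end{lemma}

\begin{proof}
The first claim follows from $\curl(e_3\times u)=-\partial_3u$. After composing $A$ on the right with a rotation, we may assume that $A^{-1}e_3$ is parallel to $e_3$. Write a polynomial $u\in E_0$ as $u(x)=Aw(y)$. Then $w$ is divergence-free, tangent to $\partial B$ and independent of $y_3$. Tangency at the two points $(y_h,\pm\sqrt{1-|y_h|^2})$ gives $w_3=0$ and $y_h\cdot w_h=0$. Hence $w_h=g\,y_h^\perp$, and $\dv w=0$ means that $g$ is radial. Conversely, every such field gives an element of $E_0$. These fields commute with each other, and their description does not involve $A$.
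\end{proof}

\section{Passing to the limit}\label{s:limit}

In this section $\nu\geq0$, $T>0$ and $\veps_n\to0$. We consider a sequence $(u_n)_n$, bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)$, of Leray solutions or of Galerkin solutions of orders $N_n\to\infty$, with $\veps=\veps_n$. When $\vphi$ is a polynomial, we extend $b(\cdot,\cdot,\vphi)$ to $H\times H$ by the formula $b(u,w,\vphi)=-\int(u\cdot\nabla\bar\vphi)\cdot w$.

\subsection{Preliminary convergence properties}

We filter the oscillations, as in \cite{Sch}.

\begin{prop}\label{p:filter}
Up to extraction, there is a real, bounded and weakly continuous function $U:[0,T]\to H$, with components $U_\lam\in L^2(0,T;V\cap E_\lam)$, such that:
\begin{itemize}
\item[(a)] $P_Ne^{tL/\veps_n}u_n\to P_NU$ uniformly on $[0,T]$, for every $N$;
\item[(b)] $e^{\ii\lam t/\veps_n}u_n\rightharpoonup U_\lam$ in $L^2(0,T;V)$, and $u_n-e^{-tL/\veps_n}U\to0$ in $L^2(0,T;H)$;
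\item[(c)] for every polynomial $\vphi\in E_\lam$,
\begin{equation}\label{eq:resonant}
\frac d{dt}\langle U_\lam,\vphi\rangle+\nu\,a(U_\lam,\vphi)+\sum_{\mu+\mu'=\lam}b(U_\mu,U_{\mu'},\vphi)=0\,.
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
For a polynomial $\vphi\in E_\lam$ and $n$ large, \eqref{eq:weak} gives
\begin{equation}\label{eq:ampl}
\frac d{dt}\bigl\langle e^{\ii\lam t/\veps_n}u_n,\vphi\bigr\rangle=-e^{\ii\lam t/\veps_n}\bigl(\nu\,a(u_n,\vphi)+b(u_n,u_n,\vphi)\bigr)\,.
\end{equation}
The right-hand side is bounded in $L^2(0,T)$. The Ascoli-Arzel\`a theorem and a diagonal extraction yield (a).

The sequence $e^{\ii\lam t/\veps_n}u_n$ is bounded in $L^2(0,T;V)$. By (a) and the Riemann-Lebesgue lemma, its component along a polynomial of $E_\mu$ tends weakly to zero if $\mu\neq\lam$. This identifies its weak limit as $U_\lam$. The strong convergence in (b) follows from (a) and from
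$$\|(1-P_N)u_n\|\leq N^{-1}|u_n|_1\leq CN^{-1}\|u_n\|_{H^1}\,.$$

We now pass to the limit in \eqref{eq:ampl}. The viscous term converges by (b). In the quadratic term we may replace $u_n$ by $e^{-tL/\veps_n}P_NU$, with an error in $L^1(0,T)$ which vanishes as $n\to\infty$ and then $N\to\infty$. For fixed $N$ we are left with a finite sum, in which only the terms with $\mu+\mu'=\lam$ survive. By the Cauchy-Schwarz inequality, the series in \eqref{eq:resonant} is a bounded quadratic form on $H$. We can therefore let $N\to\infty$.
\end{proof}

\subsection{The compensated compactness argument}

\begin{prop}\label{p:cc}
For every real $U\in H$ and every polynomial $\vphi\in E_0$,
$$\sum_{\mu\in\Sigma}b(U_\mu,U_{-\mu},\vphi)=0\,.$$
\end{prop}

\begin{proof}
By continuity and linearity, we may assume that $U$ is a polynomial and that $\vphi$ is real. Note that $U_{-\mu}=\overline{U_\mu}$.

\emph{Step 1: the waves.} Let $\mu>0$ and $w(\tau):=e^{-\ii\mu\tau}U_\mu+e^{\ii\mu\tau}U_{-\mu}$. Then $\partial_\tau w+Lw=0$. We eliminate the pressure by passing to the vorticity $\omega:=\curl w$, which satisfies $\partial_\tau\omega=\partial_3w$. Let $\xi$ be the primitive of $w$ in $\tau$ with zero mean. Then $\omega=\partial_3\xi$, and since gradients are orthogonal to $\vphi$,
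$$b(w,w,\vphi)=\int_\Omega(\omega\times w)\cdot\vphi=\int_\Omega(\partial_3\xi\times w)\cdot\vphi\,.$$
We integrate by parts in $x_3$. We have $\partial_3\vphi=0$, and the boundary term vanishes because the three vectors $\xi$, $w$ and $\vphi$ are tangent to $\partial\Omega$. Therefore the last integral also equals $\int(\partial_3w\times\xi)\cdot\vphi$. Taking the half-sum of the two expressions, we find
$$b(w,w,\vphi)=\frac12\,\frac d{d\tau}\int_\Omega(\omega\times\xi)\cdot\vphi\,.$$
Averaging over a period gives $b(U_\mu,U_{-\mu},\vphi)+b(U_{-\mu},U_\mu,\vphi)=0$.

\emph{Step 2: the mean flow.} For $v=U_0$, Lemma \ref{l:kernel} gives
$$b(v,v,\vphi)=-\int_\Omega(v\cdot\nabla\vphi)\cdot v=-\frac12\int_\Omega\vphi\cdot\nabla|v|^2=0\,.\qedhere$$
\end{proof}

Thus, for $\lam=0$, equation \eqref{eq:resonant} reduces to \eqref{eq:mean} with $v=U_0$. If $\Omega$ is non-resonant and $\lam\neq0$, the only pairs $(\mu,\mu')$ in \eqref{eq:resonant} are $(0,\lam)$ and $(\lam,0)$, and we obtain \eqref{eq:wave}. By Lemma \ref{l:dense}, both equations hold for all the test functions indicated there.

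Let $\nu>0$. Equation \eqref{eq:mean} is the parabolic equation associated with the closed non-negative form $\nu a$ on $E_0$. Its solution is unique, and the spectral theorem and Korn's inequality give
\begin{equation}\label{eq:smooth}
\|v(t)\|_{H^1}\leq C\,(1+t^{-1/2})\,\|v(0)\|\,.
\end{equation}
Leray solutions with bounded data satisfy the assumptions of this section for every $T$, by \eqref{eq:energy}. Uniqueness for \eqref{eq:mean} gives the weak convergence of the whole family. Theorem \ref{t:limit} is proved.

\subsection{Study of the limit system}

\begin{prop}\label{p:lin}
Let $\nu>0$, let $\Omega$ be non-resonant, and take $T=2$. If $\|U(0)\|\leq K$ and $0<t_1<2$, then
$$|U(t)|_1\leq C(K,t_1)\,|U(t_1)|_1\qquad\text{for }t\in[t_1,2]\,.$$
\end{prop}

\begin{proof}
By \eqref{eq:smooth}, $\|v\|_{H^1}\leq C(K,t_1)$ on $[t_1,2]$. Fix $\lam\neq0$. The form
$$(w,\vphi)\mapsto\nu\,a(w,\vphi)+b(v,w,\vphi)+b(w,v,\vphi)$$
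is bounded on $V\cap E_\lam$. It satisfies G\aa rding's inequality, because $\re b(v,w,w)=0$ and $|b(w,v,w)|\leq\|\nabla v\|\,\|w\|_{L^4}^2$. Hence the linear equation \eqref{eq:wave} has a unique solution in $L^2(t_1,2;V\cap E_\lam)$ with datum $U_\lam(t_1)$. By Lemma \ref{l:dense}, this solution is the weak limit of its Galerkin approximations $w$ in $V_N\cap E_\lam$, with $w(t_1)=P_NU_\lam(t_1)$.

The space $V_N\cap E_\lam$ is invariant under $\Lambda$, so we can test with $\Lambda w$. Lemma \ref{l:visc}, \eqref{eq:tri2} and \eqref{eq:ehrling} yield
$$\frac d{dt}|w|_1^2\leq C(K,t_1)\,\|w\|^2\leq C(K,t_1)\,|w|_1^2\,,$$
with a constant independent of $N$ and $\lam$. The same holds for $\lam=0$, where the terms in $b$ are absent. We apply Gronwall's lemma, let $N\to\infty$, and sum over $\lam$, using $|U|_1^2=\sum_\lam|U_\lam|_1^2$.
\end{proof}

\section{The viscous case}\label{s:visc}

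Here $\nu>0$ and $\Omega$ is non-resonant. The main step is to propagate a bound over a time which does not depend on the size of the data.

\begin{prop}\label{p:step}
For every $K$ there exist $M$, $N_0$ and $\veps_0>0$ such that, for $\veps\leq\veps_0$ and $N\geq N_0$, every Galerkin solution with $|u(0)|_1\leq K$ satisfies $|u|_1\leq M$ on $[0,2]$.
\end{prop}

\begin{proof}
Consider any sequence of Galerkin solutions with $\veps_n\to0$, $N_n\to\infty$ and $|u_n(0)|_1\leq K$. By \eqref{eq:energy}, Proposition \ref{p:filter} applies on $[0,2]$. By Proposition \ref{p:local}, the limit satisfies $|U|_1\leq K+1$ on $[0,\tau(K)]$. Proposition \ref{p:lin} then provides $K'\geq K+1$, depending only on $K$, such that
\begin{equation}\label{eq:Kprime}
|U(t)|_1\leq K'\qquad\text{on }[0,2]\,.
\end{equation}

Set $M:=K'+3$, and suppose that the statement fails. Then there is a sequence as above such that $|u_n|_1$ reaches the value $M$ at a first time $t_n\in[\tau(K),2]$. Let $\theta:=\min\{\tau(K),\tau(K'+1)\}$. Integrating \eqref{eq:local} over $[t_n-\theta,t_n]$, we find times $s_n$ in this interval at which $\nd{u_n(s_n)}$ is bounded. By \eqref{eq:D}, $|u_n(s_n)|_2$ is bounded as well. Hence, for every $N$,
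$$|u_n(s_n)|_1\leq\bigl|P_Ne^{s_nL/\veps_n}u_n(s_n)\bigr|_1+C/N\,.$$
Proposition \ref{p:filter}(a) and \eqref{eq:Kprime} give $\limsup_n|u_n(s_n)|_1\leq K'$.

Thus $|u_n(s_n)|_1\leq K'+1$ for large $n$. Since $t_n-s_n\leq\tau(K'+1)$, Proposition \ref{p:local} implies $|u_n(t_n)|_1\leq K'+2<M$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:NS}]
Let $u^N$ be the Galerkin solution with datum $P_Nu_0$. By \eqref{eq:energy} and Korn's inequality, there is $K=K(R)$ with the following properties: $|u^N(0)|_1\leq K$, and every interval of length $1$ contains a time at which $|u^N|_1\leq K$.

Let $M$, $N_0$ and $\veps_0$ be given by Proposition \ref{p:step}, and take $\veps\leq\veps_0$ and $N\geq N_0$. If $|u^N(t_0)|_1\leq K$, then $|u^N|_1\leq M$ on $[t_0,t_0+2]$, and we can restart from a time in $[t_0+1,t_0+2]$. By induction, $|u^N|_1\leq M$ on $\R_+$.

Now fix $\veps$ and let $N\to\infty$. The usual compactness argument, together with Lemma \ref{l:dense}, produces a Leray solution. By \eqref{eq:sob}, it is bounded in $L^4(\Omega)$ by $CM$. By fact (a) of Subsection \ref{ss:weak}, it coincides with the strong solution, which is therefore global.

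Finally, let $u$ be a Leray solution with $\|u_0\|\leq R$. There is $s\in\,]0,\delta[$ from which \eqref{eq:energy} holds and such that $\|u(s)\|_{H^1}\leq C(R,\delta)$. It remains to apply the first part, and weak-strong uniqueness, from time $s$.
\end{proof}

\section{The inviscid case}\label{s:euler}

Here $\nu=0$. We write $f_{(j)}:=(P_j-P_{j-1})f$. If $u\in H$, then $u_{(j)}\in V_j$ and $u_{(0)}=0$. By \eqref{eq:markov} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:C1}
\|u\|_{\mc C^1}\leq C\sum_jj^6\|u_{(j)}\|\leq C\,|u|_7\,.
\end{equation}

\subsection{Tame estimates}

\begin{lemma}\label{l:tame}
Let $v,w\in V_N$ and $s\in\{7,8\}$, with $v$ real in \eqref{eq:tame1}. Then
\begin{align}
|\re b(v,w,\Lambda^sw)|&\leq C\bigl(|v|_7|w|_s+|v|_s|w|_7\bigr)|w|_s\,,\label{eq:tame1}\\
|v\cdot\nabla w|_7&\leq C\,|v|_7|w|_8\,.\label{eq:tame2}
\end{align}
\end{lemma}

\begin{proof}
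For a polynomial field $z$, set $\beta_{jkl}:=b(v_{(j)},w_{(k)},z_{(l)})$. Each of the three factors is orthogonal to polynomials of lower degree, and the derivative can be moved from $w_{(k)}$ to $z_{(l)}$. Hence $\beta_{jkl}=0$ unless each index is smaller than the sum of the other two. Moreover, \eqref{eq:markov} and \eqref{eq:tangent} give
\begin{equation}\label{eq:beta}
|\beta_{jkl}|\leq C\min\{j^4k,\,k^4\}\,\|v_{(j)}\|\,\|w_{(k)}\|\,\|z_{(l)}\|\,.
\end{equation}

For \eqref{eq:tame1}, take $z=w$. By antisymmetry,
$$\re b(v,w,\Lambda^sw)=\sum_j\sum_{k<l}(\Lambda_l^s-\Lambda_k^s)\re\beta_{jkl}\,.$$
If $j\leq k$, then $l-k<j$ and $\Lambda_l^s-\Lambda_k^s\leq Cjk^{2s-1}$. The first bound in \eqref{eq:beta} shows that these terms contribute at most $C\sum_jj^6\|v_{(j)}\|\,|w|_s^2$. If $j>k$, then $|l-j|<k$ and $\Lambda_l^s\leq Cj^sl^s$. By the second bound, these terms contribute at most $C\sum_kk^5\|w_{(k)}\|\,|v|_s|w|_s$. We conclude by \eqref{eq:C1}.

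For \eqref{eq:tame2}, we estimate $\sum\Lambda_l^{7/2}|\beta_{jkl}|$ for arbitrary $z$, with the same splitting. The terms with $j\leq k$ give at most $C\sum_jj^5\|v_{(j)}\|\,|w|_8\|z\|$. Those with $j>k$ give at most $C\sum_kk^5\|w_{(k)}\|\,|v|_7\|z\|$. The claim follows by duality.
\end{proof}

Testing \eqref{eq:weak} with $\Lambda^su$, we deduce that Galerkin solutions satisfy
\begin{equation}\label{eq:Hs}
\frac d{dt}|u|_s^2\leq C\,|u|_7\,|u|_s^2\qquad(s=7,8)\,,
\end{equation}
uniformly in $\veps$ and $N$.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t:euler}]
Suppose that, for fixed $\veps$, the Galerkin solutions with data $P_Nu_0$ are bounded in the norm $|\cdot|_7$ on $[0,T]$ for all large $N$. By \eqref{eq:C1}, a subsequence converges to a Lipschitz solution. Then $T_\veps>T$, by fact (b) of Subsection \ref{ss:weak}. Statement (i) now follows from \eqref{eq:Hs} and \eqref{eq:sob}.

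For (ii), fix $K$ and $T$. Consider a sequence of Galerkin solutions with $\veps_n\to0$, $N_n\to\infty$ and $|u_n(0)|_8\leq K$, and assume that $|u_n|_7$ is bounded on some interval $[0,T']$. By \eqref{eq:Hs}, $|u_n|_8$ is bounded there too. So Proposition \ref{p:filter} applies, $|U|_8$ is bounded, and
\begin{equation}\label{eq:unif}
|u_n(t)|_7\longrightarrow|U(t)|_7\qquad\text{uniformly on }[0,T']\,.
\end{equation}

By \eqref{eq:mean}, $v=U_0$ is constant in time, and $|v|_8\leq K$. Let $\lam\neq0$. By \eqref{eq:wave} and \eqref{eq:tame2}, $\partial_tU_\lam$ is bounded in the norm $|\cdot|_7$, so we may test \eqref{eq:wave} with $\Lambda^7U_\lam$. Lemma \ref{l:tame}, extended by density, gives
$$\frac d{dt}|U_\lam|_7^2\leq2C_1K\,|U_\lam|_7^2\,,$$
where $C_1$ depends only on $\Omega$. Summing over $\lam$, we obtain $|U(t)|_7\leq Ke^{C_1Kt}$.

Set $M:=Ke^{C_1KT}+1$. We claim that $|u|_7<M$ on $[0,T]$ for all Galerkin solutions with $|u(0)|_8\leq K$, provided $\veps$ is small and $N$ is large. Otherwise there is a sequence as above for which $|u_n|_7$ first reaches $M$ at times $t_n\leq T$, with $t_n\to t_*$. By \eqref{eq:Hs}, $|u_n|_7$ stays bounded on $[0,T']$ for some $T'>t_*$. Then \eqref{eq:unif} gives $M\leq Ke^{C_1KT}$, which is false. The claim, with $K=CR$, proves (ii).
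\end{proof}

\section{Non-resonant ellipsoids}\label{s:res}

We prove Theorem \ref{t:generic}. The change of unknown $u(x)=Aw(y)$ identifies $V_N$ with the corresponding space $W_N$ for the unit ball. The matrix of $L$ is then $\mc G^{-1}\mc K$, where $\mc G$ and $\mc K$ are the matrices of the forms
$$\int_BAw\cdot A\bar\vphi\qquad\text{and}\qquad\int_B(e_3\times Aw)\cdot A\bar\vphi\,.$$
Choose a basis of $W_N$ with rational coefficients. The entries of $\mc G/\pi$ and $\mc K/\pi$ are then polynomials in $A$ with rational coefficients. By Lemma \ref{l:kernel}, the multiplicity of the eigenvalue $0$ does not depend on $A$. Therefore
$$\mc R_N(A):=\prod\,(\ii\lam_1+\ii\lam_2+\ii\lam_3)\,,$$
where the product runs over all triples of non-zero eigenvalues on $V_N$, counted with multiplicity, is a rational function of $A$ with rational coefficients. The ellipsoid is non-resonant if and only if $\mc R_N(A)\neq0$ for all $N$.

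For $A=\operatorname{diag}(1,1,c)$, the function $\mc R_N$ belongs to $\mathbb Q(\sigma)$, where $\sigma:=c^2$. Both assertions of the theorem will follow if we show that \emph{this function of $\sigma$ is not identically zero}.

By Lemma \ref{l:poly}, the eigenvalue problem for these spheroids reads
\begin{equation}\label{eq:eig}
w_h^\perp-\ii\lam w_h=\nabla_hp\,,\qquad-\ii\lam\sigma w_3=\partial_3p\,,\qquad w\in W_N\,,
\end{equation}
with $p$ a polynomial. In this section derivatives are taken in $y$. The matrix $\mc K$ does not depend on $\sigma$. The matrix $\mc G$ remains positive definite at $\sigma=0$, because $w_h=0$ implies $\partial_3w_3=0$, and then $w=0$ by tangency. By Rellich's theorem on analytic Hermitian families, the non-zero eigenvalues $\lam(\sigma)$ can be labelled as real-analytic functions on $[0,+\infty[$. They are algebraic, and they never vanish.

The problem is invariant under rotations about $e_3$ and under the reflection $y_3\mapsto-y_3$. We may thus work in \emph{sectors}, in which the cylindrical components of $w$ are proportional to $e^{\ii m\theta}$ and have a given parity in $y_3$. We call a sector \emph{even} if $w_h$ is even and $w_3$ is odd in $y_3$.

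\paragraph*{Step 1: flat spheroids.} \emph{If $\lam\notin\{0,\pm1\}$ is an eigenvalue at $\sigma=0$ in some sector, then the sector is even, $m\lam>0$ and $|\lam|<1/3$.}

Indeed, $p$ is independent of $y_3$, and so is $w_h$, since $\lam\neq\pm1$. Hence $w_3=-y_3\dv_hw_h+f(y_h)$. Tangency on the two hemispheres gives $f=0$, so the sector is even. Together with the curl of the first equation in \eqref{eq:eig}, it also gives
\begin{equation}\label{eq:rossby}
y_h\cdot w_h=(1-|y_h|^2)\dv_hw_h\,,\qquad\dv_hw_h=\ii\lam\curl_hw_h\,.
\end{equation}
In polar coordinates, let $r^de^{\ii m\theta}(\gamma_1e_r+\gamma_2e_\theta)\neq0$ be the homogeneous part of $w_h$ of highest degree. Since it is a polynomial, $|m|\leq d+1$. The leading terms of \eqref{eq:rossby} yield
$$(d+2)\gamma_1+\ii m\gamma_2=0\,,\qquad-\gamma_1=\ii\lam\bigl((d+1)\gamma_2-\ii m\gamma_1\bigr)\,.$$
If $m=0$, these relations force $\lam=0$. Therefore $m\neq0$ and
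$$\lam=\frac m{(d+1)(d+2)-m^2}\,\cdotp$$
The case $|m|=d+1$ gives $\lam=\pm1$, which is excluded. So $|m|\leq d$, and $|\lam|\leq d/(3d+2)<1/3$.

\paragraph*{Step 2: long spheroids.} \emph{In an even sector with $m\neq0$, every eigenvalue satisfies $C^{-1}\leq|\lam(\sigma)|\sqrt\sigma\leq C$ for large $\sigma$.} Here constants may depend on $N$.

Normalize the eigenvector by $\|w_h\|=1$, and recall that $\|w_h\|$ is a norm on $W_N$. The form $\int_Bw_h^\perp\cdot\bar\vphi_h$ vanishes when $w_3=\vphi_3=0$. Indeed, on each horizontal disc, $w_h^\perp$ is then a gradient, while $\vphi_h$ is divergence-free and tangent. Since $W_N$ has finite dimension, it follows that
$$|\lam|\,(1+\sigma\|w_3\|^2)=\Bigl|\int_Bw_h^\perp\cdot\bar w_h\Bigr|\leq C\,\|w_3\|\,.$$
This proves the upper bound.

Next, \eqref{eq:eig} implies
$$\partial_3w_3=-\ii\lam\curl_hw_h\,,\qquad\partial_3(w_h^\perp-\ii\lam w_h)=-\ii\lam\sigma\nabla_hw_3\,.$$
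Since $w_3$ is odd in $y_3$, the first relation gives $\|w_3\|\leq C|\lam|$. For large $\sigma$, the second one then gives $\|\partial_3w_h\|\leq C\lam^2\sigma$. Suppose that $\lam^2\sigma\to0$ along a sequence $\sigma\to\infty$. A limit of the eigenvectors is a non-zero field in the same sector, with $\partial_3w=0$. By the proof of Lemma \ref{l:kernel} it is axisymmetric, which contradicts $m\neq0$.

\paragraph*{Step 3: analytic continuation.}
Assume that $\mc R_N\equiv0$. Then three non-zero branches satisfy
\begin{equation}\label{eq:triad}
\lam_1(\sigma)+\lam_2(\sigma)+\lam_3(\sigma)=0\qquad\text{for all }\sigma\geq0\,.
\end{equation}
By Step 1, each $\lam_j(0)$ either equals $\pm1$ or satisfies $0<|\lam_j(0)|<1/3$. No sum of two such numbers equals $\pm1$. Hence, \emph{in any relation of the form \eqref{eq:triad}, none of the $\lam_j(0)$ equals $\pm1$}. In particular $\lam_1$ belongs to an even sector with $m\neq0$, and $m\lam_1(\sigma)>0$ for all $\sigma\geq0$.

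By Step 2, the Puiseux expansion of $\lam_1$ at infinity starts with $\kappa\sigma^{-1/2}$, where $m\kappa>0$. Continue the three functions once along a large circle in the complex $\sigma$-plane. The characteristic polynomial of each sector has coefficients which are rational in $\sigma$. We therefore obtain three non-zero branches $\tilde\lam_j$ of the same sectors, and they still satisfy \eqref{eq:triad}.

Now $\tilde\lam_1\sim-\kappa\sigma^{-1/2}$ as $\sigma\to+\infty$. Since $\tilde\lam_1$ never vanishes on $[0,+\infty[$, we get $m\tilde\lam_1(0)<0$. By Step 1, this forces $\tilde\lam_1(0)=\pm1$, which we have just excluded. Theorem \ref{t:generic} is proved.\qed

\appendix
\section{Appendix -- Inequalities for polynomials}\label{app}

We use the classical link between polynomials on balls and on spheres (see \cite{DX}). Let $\mathbb S^4\subset\R^3\times\R^2$ be the unit sphere, and lift $f$ to $F(y,z):=f(Ay)$. The projection $(y,z)\mapsto y$ sends the surface measure to a multiple of the Lebesgue measure of $B$, and $\Lambda$ lifts to $1-\Delta_{\mathbb S^4}$. The Sobolev inequality in dimension four and the chain rule give
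\begin{equation}\label{eq:sob}
\|f\|_{L^4}\leq C\,|f|_1\,,\qquad|f|_s\leq C_s\|f\|_{H^s(\Omega)}\quad(s\in\mathbb N)\,.
\end{equation}

Polynomials of degree at most $N$ on $\mathbb S^4$ form a rotation-invariant space of dimension $O(N^4)$. Hence $\|f\|_{L^\infty}\leq CN^2\|f\|$ for $f\in\mc P_N$ and $N\geq1$. With Markov's inequality $\|\nabla f\|_{L^\infty}\leq CN^2\|f\|_{L^\infty}$, we get
\begin{equation}\label{eq:markov}
\|f\|_{\mc C^1(\overline\Omega)}\leq CN^4\|f\|\qquad\forall\,f\in\mc P_N\,.
\end{equation}

Let $v\in\mc C^1(\overline\Omega)$ be tangent to $\partial\Omega$, and set $\tilde v:=A^{-1}v$. Then
$$v\cdot\nabla=(1-|y|^2)\,\tilde v\cdot\nabla_y+(y\cdot\tilde v)\,\mc E+(y\times\tilde v)\cdot Z\,,$$
and $|y\cdot\tilde v|\leq C\|v\|_{\mc C^1}(1-|y|^2)$. Therefore
\begin{equation}\label{eq:tangent}
\|v\cdot\nabla f\|\leq C\,\|v\|_{\mc C^1}\,|f|_1\,.
\end{equation}

\begin{lemma}
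For every $\eta>0$ there is $C_\eta$ such that all polynomials $f$ satisfy
\begin{align}
|f|_2+\|f\|_{W^{1,4}}+\|Zf\|_{H^1}&\leq C\,\nd f\,,\label{eq:D}\\
\|f\|_{W^{1,7/2}}+\|Xf\|_{L^4}&\leq\eta\,\nd f+C_\eta\|f\|\,.\label{eq:ehrling}
\end{align}
\end{lemma}

\begin{proof}
The quantity $\nd f$ controls the $L^2$ norms of $\nabla f$, of $Z\nabla f$ and of $(1-|y|^2)^{1/2}\nabla^2f$. The commutator $[\partial_p,Z]$ is a first order operator. This bounds $\|Zf\|_{H^1}$ and, by the last expression in \eqref{eq:Lambda}, also $|f|_2$. The $W^{1,4}$ bound is \eqref{eq:sob} applied to $f$ and $\nabla f$.

If \eqref{eq:ehrling} fails, there are polynomials with $\nd{f_n}=1$ and $\|f_n\|\to0$ for which the left-hand side exceeds $\eta$. The sequence $(f_n)_n$ is bounded in $W^{1,4}(\Omega)\cap H^2_{\rm loc}(\Omega)$, and $(Zf_n)_n$ is bounded in $H^1(\Omega)$. By compact embeddings, $f_n$ and $Zf_n$ tend to zero in $L^4(\Omega)$, and $\nabla f_n$ tends to zero in $L^4_{\rm loc}(\Omega)$. On a thin layer along $\partial\Omega$, the $L^{7/2}$ norm of $\nabla f_n$ and the $L^4$ norm of $(1-|y|^2)^{1/2}\nabla f_n$ are small uniformly in $n$, by the $W^{1,4}$ bound. So the left-hand side tends to zero, a contradiction.
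\end{proof}

\end{document}
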